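\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{pro}{Proposition}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\Ob}{\overline\Omega}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\bd}{\mathbf d}
\newcommand{\ba}{\mathbf a}

\begin{document}

\title{Global existence and stability of expanding solutions of ideal compressible magnetohydrodynamics with a vacuum boundary}
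\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct global smooth solutions of the three-dimensional ideal compressible MHD equations, without viscosity, resistivity or damping, for a plasma cloud with a physical vacuum boundary. Every adiabatic exponent $\gamma>1$ is allowed. The domain, density, entropy and magnetic field need no symmetry or smallness, provided that the initial velocity is sufficiently expansive. We also prove that every solution which expands linearly in time is nonlinearly stable, and we find its asymptotic behavior.
\end{abstract}

\noindent\textbf{Keywords:} Ideal compressible MHD; physical vacuum; expanding solutions; global existence and stability.

\tableofcontents

\section{Introduction}

We study the equations of ideal compressible magnetohydrodynamics (MHD)
\begin{equation}\label{mhd}
\begin{cases}
\partial_t\rho+\dv(\rho u)=0,\\
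\rho(\partial_tu+u\cdot\nabla u)+\nabla p=\curl B\times B,\\
\partial_tB+u\cdot\nabla B=B\cdot\nabla u-B\dv u,\qquad \dv B=0,\\
\partial_tp+u\cdot\nabla p+\gamma p\dv u=0
\end{cases}
\end{equation}
in a bounded moving domain $\Omega(t)\subset\R^3$. Here $\rho$, $u$, $p$ and $B$ are the density, velocity, pressure and magnetic field, and $\gamma>1$. The plasma is surrounded by vacuum, so that
\begin{equation}\label{bc}
p=0,\quad B=0\quad\text{on }\partial\Omega(t),\qquad \partial\Omega(t)\text{ moves with velocity }u.
\end{equation}
Put $\alpha=1/(\gamma-1)$. A \emph{defining function} of a bounded smooth domain $\Omega_0$ is a function $w_0\in C^\infty(\overline{\Omega_0})$ with $w_0>0$ in $\Omega_0$, and with $w_0=0$, $\nabla w_0\ne0$ on $\partial\Omega_0$. We call the initial data on $\Omega_0=\Omega(0)$ \emph{admissible} if
\begin{equation}\label{adm}
\rho_0=w_0^\alpha m_0,\qquad p_0=(w_0\pi_0)^{\alpha+1},\qquad B_0=w_0^{1+\alpha/2}b_0,\qquad \dv B_0=0,
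\end{equation}
where $u_0,m_0,\pi_0,b_0\in C^\infty(\overline{\Omega_0})$ and $m_0,\pi_0>0$ on $\overline{\Omega_0}$. The first two conditions are the physical vacuum condition with a smooth entropy. The third says that the Alfv\'en velocity $B_0/\sqrt{\rho_0}$ is smooth and vanishes on the boundary. It holds for every smooth divergence-free field supported in $\Omega_0$, and for $B_0=\curl(w_0^{2+\alpha/2}\psi)$ with any smooth $\psi$.

We first recall what is known about global solutions. Smooth solutions of the compressible Euler and ideal MHD equations can break down in finite time \cite{Sid85,Ram}. For incompressible ideal MHD, a strong background field gives global solutions \cite{BSS}, also in the two-dimensional plasma--vacuum problem \cite{Cai}. In the inviscid compressible case, the global theorems that we know rely on dissipation. Li and Qiao \cite{LQ} keep the resistivity. Qiao, Wu, Xu and Zhai \cite{QWXZ} remove it, but add a damping term to the momentum equation. Both papers treat small perturbations of a Diophantine constant field on the torus. For \eqref{mhd} with a free boundary, Trakhinin and Wang \cite{TW} and Lindblad and Zhang \cite{LZ} proved local well-posedness when the density is positive on the boundary. Special global solutions of \eqref{mhd} have long been used in astrophysics, notably the self-similar magnetic clouds with $\gamma=4/3$ introduced by Low \cite{Low,GL}. We know of no earlier open set of data for which \eqref{mhd} has global smooth solutions.

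Without a magnetic field, expansion is known to prevent breakdown. This was shown by Serre \cite{Serre} and Grassin \cite{Gra} when the sound speed is smooth across the vacuum. For the physical vacuum, whose local theory is due to Coutand and Shkoller \cite{CS} and Jang and Masmoudi \cite{JM}, Sideris \cite{Sid17} constructed global affine motions. Had\v zi\'c and Jang \cite{HJ} proved their stability for $\gamma\le5/3$, and Shkoller and Sideris \cite{SS} for all $\gamma$. Later works allow a variable entropy \cite{RHJ}, general small densities \cite{PHJ}, and spherically symmetric relativistic gases \cite{DHL}. Hu, Tu, Wang and Wen \cite{HTWW} carried the method of \cite{SS} over to compressible elastodynamics in the whole space. They divide the flow map by $1+t$. This produces a damping term and puts a decaying factor in front of the nonlinearity, so that time-weighted energy estimates close without dispersion. We use this idea to obtain global solutions of \eqref{mhd}--\eqref{bc}.

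By an \emph{embedding} we mean an injective smooth map of a closed domain into $\R^3$ with positive Jacobian. A solution is \emph{smooth} if its flow map $X(t,\cdot):\overline{\Omega_0}\to\overline{\Omega(t)}$ is an embedding for each $t$ and is $C^\infty$ in $(t,x)$ up to the boundary. It is \emph{freely expanding} if it is smooth for all $t\ge0$ and $X(t)/(1+t)$ converges in $C^\infty(\overline{\Omega_0})$ to an embedding $X_\infty$ as $t\to\infty$.

\begin{theorem}[Global existence]\label{thm1}
Let $\gamma>1$, and let $(\rho_0,p_0,B_0)$ satisfy \eqref{adm}. Let $U$ be a smooth vector field such that $x\mapsto(1-\theta)x+\theta U(x)$ is an embedding of $\overline{\Omega_0}$ for every $\theta\in[0,1]$. Then there is $\Lambda_0>0$ such that, for all $\Lambda\ge\Lambda_0$, the problem \eqref{mhd}--\eqref{bc} with $u_0=\Lambda U$ has a unique global smooth solution. This solution is freely expanding.
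\end{theorem}

One may take $U(x)=Ax$ for any matrix $A$ with no eigenvalue in $(-\infty,0]$. If $\Omega_0$ is convex, one may take any $U$ with $\nabla U+\nabla U^\top>0$. By scaling, it is equivalent to keep $u_0=U$ and replace $(p_0,B_0)$ by $(\Lambda^{-2}p_0,\Lambda^{-1}B_0)$. The next theorem places no such size condition on the reference solution.

\begin{theorem}[Stability]\label{thm2}
Let $\gamma>1$, and let $\bar X$ be the flow map of a freely expanding solution with admissible data $(\bar u_0,\bar m_0,\bar\pi_0,\bar b_0)$ on $\Omega_0$ and defining function $w_0$. There are $N\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $\Theta$ be an embedding of $\overline{\Omega_0}$, consider admissible data on $\Theta(\Omega_0)$ with defining function $w_0\circ\Theta^{-1}$, and set
\[
\Delta_k=\|\Theta-\mathrm{id}\|_{C^k}+\|(u_0,m_0,\pi_0,b_0)\circ\Theta-(\bar u_0,\bar m_0,\bar\pi_0,\bar b_0)\|_{C^k}.
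\]
If $\Delta_N\le\varepsilon$, these data have a unique global smooth solution. It is freely expanding, and for all $k\ge0$ and $t\ge0$,
\[
\frac{\|X(t)\circ\Theta-\bar X(t)\|_{C^k}}{1+t}+\|\partial_tX(t)\circ\Theta-\partial_t\bar X(t)\|_{C^k}\le C_k\Delta_{2k+N}.
\]
\end{theorem}

Thus the data of freely expanding solutions form a nonempty open set. Corollary \ref{cor} applies Theorem \ref{thm2} to self-similar clouds of Low's type and to magnetic perturbations of Sideris' affine motions.

\begin{theorem}[Asymptotic behavior]\label{thm3}
Let $\nu=\min\{1,3(\gamma-1)\}$. Every freely expanding solution with admissible data satisfies $\rho\le C(1+t)^{-3}$ and, in $\Omega(t)$ and for all $i\ge0$,
\begin{gather*}
\Big|\nabla^i\Big(u-\frac{x}{1+t}\Big)\Big|\le C_i(1+t)^{-\nu-i}\log(2+t),\\
\Big|\nabla^i\frac p\rho\Big|\le C_i(1+t)^{-3(\gamma-1)-i},\qquad
\Big|\nabla^i\frac B{\sqrt\rho}\Big|\le C_i(1+t)^{-\frac12-i}.
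\end{gather*}
The limit $\mathfrak m=\lim_{t\to\infty}(1+t)\int_{\Omega(t)}|B|^2dx$ exists, and it is positive unless $B_0\equiv0$. If $\gamma>4/3$, then
\begin{equation}\label{log}
X(t)=tX_\infty+X_1\log(1+t)+X_2+o(1)\ \text{ in }C^\infty(\overline{\Omega_0}),\qquad \int_{\Omega_0}\rho_0X_\infty\cdot X_1\,dx=-\frac{\mathfrak m}2.
\end{equation}
\end{theorem}

So for $\gamma>4/3$ every nonzero magnetic field causes a logarithmic deviation from free motion. We work with $C^\infty$ data and do not track $N$. Fields that vanish on the boundary more slowly than in \eqref{adm}, and fields in the vacuum region, are not treated.

After the rescaling of \cite{SS,HTWW}, the pressure force and the Lorentz force carry different decaying factors; see \eqref{resc}. Two difficulties remain. The first is that the energy does not control the gradient of the displacement. In \cite{HTWW} this control comes from the Hookean stress, and in \cite{HJ,SS} from the transport of vorticity, which the Lorentz force destroys. We pull the displacement back to the reference domain. The linearized equations then involve two first-order operators $S$ and $K$ that do not depend on time. We estimate them with the weights of Jang and Masmoudi \cite{JM}, and no estimate of the vorticity is needed.

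The second difficulty is that for $\gamma>4/3$ the gas pressure becomes negligible compared with the magnetic pressure. The electric current contributes a first-order term to the linearized equations. Bounding this term by the acoustic energy gives a coefficient that is integrable in time only if $\gamma<5/3$. We include the term in the energy instead. Inequality \eqref{lowbeta} bounds it by the magnetic part of the energy alone, even where the field has zeros. This covers all $\gamma>1$.

The resulting linear estimate is uniform in time. We apply the Nash--Moser theorem \cite{Ham} directly on the half-line, so no local existence theorem is used. Nash--Moser iteration was used for free boundaries in \cite{Lin,TW}. Makino \cite{Mak} used it for spherically symmetric physical vacuum problems, together with the square root of the distance to the boundary as a variable. The linearization follows the displacement formalism of \cite{BFKK} and Alinhac's good unknown \cite{Ali}.

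Section \ref{sec2} states and proves the Lagrangian form of our result, Theorem \ref{thmL}. Section \ref{sec3} returns to Eulerian coordinates, proves Theorems \ref{thm1}--\ref{thm3}, and discusses explicit solutions.

\section{Global solutions in Lagrangian coordinates}\label{sec2}

\subsection{Reformulation on a fixed domain}

Extend $w_0$ to a large ball so that it is negative outside $\overline{\Omega_0}$, and approximate it in $C^1$ by a polynomial $w$. The part $\Omega$ of the ball where $w>0$ is a smooth domain with defining function $w$. It is isotopic to $\Omega_0$, so there is an embedding $\xi_0$ of $\Ob$ onto $\overline{\Omega_0}$. We fix $\Omega$ and $w$. That $w$ is a polynomial matters only in Section \ref{seclin}. Two defining functions differ by a smooth positive factor, so we may assume that $w_0\circ\xi_0=w$.

Let $\xi(t,y)=X(t,\xi_0(y))$ and $\mathcal J=\det\nabla\xi$, where $(\nabla\xi)^i_k=\partial_k\xi^i$. The equations for $\rho$, $p$ and $B$ integrate to
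\begin{equation}\label{frozen}
\rho\circ\xi=\frac{w^\alpha m}{\mathcal J},\qquad p\circ\xi=\frac{(w\pi)^{\alpha+1}}{\mathcal J^{\gamma}},\qquad B\circ\xi=\frac{w^{1+\alpha/2}}{\mathcal J}\,\nabla\xi\,b,
\end{equation}
where, with $\mathcal J_0=\det\nabla\xi_0$,
\begin{equation}\label{data}
m=\mathcal J_0\,m_0\circ\xi_0,\qquad \pi=\mathcal J_0^{1/\alpha}\pi_0\circ\xi_0,\qquad b=\mathcal J_0(\nabla\xi_0)^{-1}b_0\circ\xi_0 .
\end{equation}
For any map $\eta$ with positive Jacobian, write
\[
F=\nabla\eta,\qquad J=\det F,\qquad \nabla_\eta=F^{-\top}\nabla,\qquad \Phi=J^{-1}F^\top F.
\]
For vector fields $f$ and $g$ we have the standard identities
\begin{equation}\label{cross}
F^\top(Ff\times Fg)=J\,f\times g,\qquad \nabla_\eta\times f=J^{-1}F\curl(F^\top f).
\end{equation}
Set $h=w\pi J^{-1/\alpha}$ and $\mathsf B=w^{1+\alpha/2}J^{-1}Fb$. By \eqref{cross}, the current is
\[
\mathsf j:=\nabla_\eta\times\mathsf B=w^{\alpha/2}J^{-1}Fq,\qquad q:=w\curl(\Phi b)+\Big(1+\frac\alpha2\Big)\nabla w\times\Phi b.
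\]
Define
\begin{equation}\label{PM}
P(\eta)=\frac{(\alpha+1)\pi^\alpha}{m}\nabla_\eta h,\qquad
M(\eta)=\frac{w^{1-\alpha/2}}{m}Fb\times\mathsf j=\frac wmF^{-\top}(b\times q).
\end{equation}
These are second-order operators with coefficients that are smooth on $\Ob$. By \eqref{frozen}, $P(\xi)$ is $\rho^{-1}\nabla p$ and $M(\xi)$ is $\rho^{-1}B\times\curl B$, both composed with $\xi$. The momentum equation is therefore the case $\kappa=1$ of
\begin{equation}\label{lag}
\partial_t^2\xi+\kappa^2\big(P(\xi)+M(\xi)\big)=0,\qquad (\xi,\partial_t\xi)|_{t=0}=(\xi_0,V_0),
\end{equation}
with $V_0=u_0\circ\xi_0$. No boundary condition is imposed. We regard
\[
\bd=(\kappa,m,\pi,b,\xi_0,V_0)
\]
as the data, all smooth and with $m,\pi>0$. In this section $b$ need not satisfy any constraint. The terms \emph{smooth} and \emph{freely expanding} apply to $\xi$ as they do to $X$.

\begin{theorem}\label{thmL}
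Let $\bar\xi$ be a freely expanding solution of \eqref{lag} with data $\bar\bd$, where $\bar\kappa\in[0,1]$. There are $N\in\mathbb N$ and $\varepsilon_1>0$ such that, if $\|\bd-\bar\bd\|_{C^N}\le\varepsilon_1$, then \eqref{lag} has a unique global smooth solution $\xi$ with data $\bd$. It is freely expanding, and for all $k\ge0$ and $t\ge0$,
\begin{equation}\label{lip}
(1+t)^{-1}\|\xi-\bar\xi\|_{C^k}+\|\partial_t\xi-\partial_t\bar\xi\|_{C^k}\le C_k\|\bd-\bar\bd\|_{C^{2k+N}}.
\end{equation}
\end{theorem}

The proof occupies the rest of this section.

\subsection{Perturbations of expanding solutions}

Set
\[
\lambda=3(\gamma-1),\qquad \nu=\min\{1,\lambda\},\qquad \delta=\nu/4.
\]
For a constant $a>0$ we have $P(a\eta)=a^{-1-\lambda}P(\eta)$ and $M(a\eta)=a^{-2}M(\eta)$. As in \cite{SS,HTWW}, we put $\xi=(1+t)\eta$. Then \eqref{lag} becomes
\begin{equation}\label{resc}
\partial_t^2\eta+\frac2{1+t}\partial_t\eta+\frac{\kappa^2}{(1+t)^{2+\lambda}}P(\eta)+\frac{\kappa^2}{(1+t)^3}M(\eta)=0.
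\end{equation}
Let $\tau=\log(1+t)$, and let a prime denote $\partial_\tau$. Then $\partial_t\xi=\eta+\eta'$. With $\ba=(\kappa,m,\pi,b)$, the problem reads
\begin{equation}\label{Psi}
\Psi(\ba,\eta):=\eta''+\eta'+\kappa^2e^{-\lambda\tau}P(\eta)+\kappa^2e^{-\tau}M(\eta)=0,\qquad (\eta,\eta')(0)=(\xi_0,V_0-\xi_0).
\end{equation}
If $\xi$ is freely expanding, then $P(\eta)$ and $M(\eta)$ are bounded in every $C^k(\Ob)$. Integrating the equation for $e^\tau\eta'$ gives
\begin{equation}\label{rate}
\|\eta'\|_{C^k}+\|\eta''\|_{C^k}\le C_k(1+\tau)e^{-\nu\tau}.
\end{equation}

We next linearize \eqref{Psi}. For a number $s$, vector fields $b,\omega$ and a matrix field $\Gamma$, all independent of time, define
\begin{gather*}
S_sz=w\dv z+s\,z\cdot\nabla w,\qquad Sz=S_\alpha z+w\,\omega\cdot z,\\
Y=w\,b\cdot\nabla,\qquad Kz=Yz-w\,b\dv z-\Gamma z.
\end{gather*}
Let $\mu_1=\kappa_1e^{-\lambda\tau/2}$ and $\mu_2=\kappa_2e^{-\tau/2}$, where $|\kappa_1|,|\kappa_2|\le2$. We consider operators of the form
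\begin{equation}\label{L}
\begin{split}
\cL z={}&G(z''+z')-\mu_1^2\nabla(\phi Sz)+\mu_2^2\big[w\,b\times\curl(\Phi Kz)+Yz\times q\big]\\
&+e^{-\delta\tau}\big[C_0z+C_1z'+\mu_1C_2Sz+\mu_2C_3Kz\big],
\end{split}
\end{equation}
where $G$ and $\Phi$ are symmetric positive matrices and $\phi>0$.

\begin{lemma}\label{lemlin}
Let $\Psi_\eta$ be the derivative of $\Psi$ with respect to $\eta$, at any $\eta$ with $J>0$. Then $mF^\top\Psi_\eta(Fz)=\cL z$, where $\kappa_1=\kappa_2=\kappa$, where $b,\Phi,q$ are as in \eqref{PM}, and
\begin{gather*}
G=mF^\top F,\qquad \phi=\gamma\pi^{\alpha+1}J^{-1/\alpha},\qquad \omega=\alpha\nabla\log\pi,\\
\Gamma z=\Big(1+\frac\alpha2\Big)(z\cdot\nabla w)b+w\,z\cdot\nabla b .
\end{gather*}
Each $C_i$ is a sum of terms of the following form: one of $e^{\delta\tau}F'$, $e^{\delta\tau}F''$, $e^{\delta\tau}\mu_j$, $e^{\delta\tau}\mu_j^2$, multiplied by a smooth function of $y\in\Ob$ and of the spatial derivatives of $(m,\pi,b,\eta)$ of order at most three.
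\end{lemma}

\begin{proof}
Let $\dot f$ be the variation of a quantity $f$ when $\eta$ varies in the direction $\zeta=Fz$, and put $f^\sharp=\dot f-z\cdot\nabla f$. The operation $\sharp$ is a derivation, and it commutes with $\nabla_\eta$. Since $\partial_kF^i_j=\partial_jF^i_k$, we have $F^\sharp=F\nabla z$ and $J^\sharp=J\dv z$. Hence
\[
h^\sharp=-\alpha^{-1}\pi J^{-1/\alpha}Sz,\qquad \mathsf B^\sharp=w^{\alpha/2}J^{-1}FKz.
\]
The variation of $\nabla_\eta h$ is $\nabla_\eta h^\sharp+(z\cdot\nabla)\nabla_\eta h$. Since $(\alpha+1)/\alpha=\gamma$, we get
\[
mF^\top\dot P=-\nabla(\phi Sz)+\phi\,\omega\,Sz+(\alpha+1)\pi^\alpha F^\top(z\cdot\nabla)\nabla_\eta h.
\]
In the same way,
\[
m\dot M=w^{1-\alpha/2}\big[(b\cdot\nabla\zeta)\times\mathsf j+Fb\times(\nabla_\eta\times\mathsf B^\sharp)+Fb\times(z\cdot\nabla\mathsf j)\big].
\]
Applying \eqref{cross} to these three terms, we find
\begin{align*}
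mF^\top\dot M={}&\big(Yz+F^{-1}(YF)z\big)\times q+w\,b\times\curl(\Phi Kz)+\frac\alpha2\,b\times(\nabla w\times\Phi Kz)\\
&+F^\top\Big[Fb\times\Big(\frac\alpha2(z\cdot\nabla w)J^{-1}Fq+w\,z\cdot\nabla(J^{-1}Fq)\Big)\Big].
\end{align*}
No negative or fractional power of $w$ remains. Finally,
\[
mF^\top(\zeta''+\zeta')=G(z''+z')+2mF^\top F'z'+mF^\top(F''+F')z .
\]
Combining the three formulas proves the lemma.
\end{proof}

\subsection{Weighted spaces}

Let $(T_1,T_2,T_3)=\nabla w\times\nabla$. These fields satisfy $T_iw=0$, and near $\partial\Omega$ they span the tangent planes of the level sets of $w$. A \emph{word} $Z$ is a product of letters chosen from $\partial_1,\partial_2,\partial_3,T_1,T_2,T_3$. We write $|Z|$ for its length and $n(Z)$ for the number of its letters of the form $\partial_i$. For $s>-1$ define
\[
\|f\|_{k,s}^2=\sum_{|Z|\le k}\int_\Omega w^{s+n(Z)}|Zf|^2\,dy.
\]
Hardy's inequality states that
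\begin{equation}\label{hardy}
\|f\|_{0,s}\le C\big(\|f\|_{0,s+2}+\|\nabla f\|_{0,s+2}\big),\qquad s>-1.
\end{equation}
Near $\partial\Omega$ we use coordinates $(y',w)$, with $y'$ a local coordinate on $\partial\Omega$. There \eqref{hardy} holds with $\partial_w$ in place of $\nabla$.

Let $\cO(k,n)$ be the set of finite sums of operators $aZ$ with $|Z|\le k$ and $n(Z)\le n$, where $a$ is a fixed smooth scalar or matrix coefficient. We put $\cO(k,n)=\{0\}$ if $k<0$ or $n<0$. Then $\cO(k,n)\cO(k',n')\subset\cO(k+k',n+n')$, and
\begin{equation}\label{Omap}
\|Of\|_{0,s+n}\le C\|f\|_{k,s}\qquad\text{for }O\in\cO(k,n).
\end{equation}

We also need a scale of norms with the usual product and interpolation inequalities. The set
\[
\widehat\Omega=\{(y,r)\in\Ob\times\R:\ r^2=w(y)\}
\]
is a compact smooth hypersurface without boundary. By Whitney's theorem \cite{Whi}, the map $f\mapsto\hat f$, $\hat f(y,r)=f(y)$, identifies $C^\infty(\Ob)$ with the smooth functions on $\widehat\Omega$ that are even in $r$. We set $|f|_k=\|\hat f\|_{C^k(\widehat\Omega)}$.

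\begin{lemma}\label{lemnorm}
Let $k_0=\lceil\alpha\rceil+3$ and $s>-1$. For $f\in C^\infty(\Ob)$,
\begin{gather}
|\partial_if|_k\le C|f|_{k+2},\qquad C^{-1}|f|_k\le\|f\|_{C^k(\Ob)}\le C|f|_{2k},\label{n1}\\
\sup_\Omega w^{n(Z)/2}|Zf|\le C|f|_{|Z|},\qquad \|f\|_{k,s}\le C|f|_k,\label{n2}\\
|f|_k\le C\|f\|_{k+k_0,\alpha}.\label{n3}
\end{gather}
\end{lemma}

\begin{proof}
Only a neighborhood of the boundary needs attention. There $(y',r)$ are coordinates on $\widehat\Omega$, and $\partial_w=(2r)^{-1}\partial_r$. Since $\hat f$ is even,
\[
\partial_wf=\frac12\int_0^1(\partial_r^2\hat f)(y',\theta r)\,d\theta .
\]
This gives \eqref{n1}.

A word $Z$ is a combination, with smooth coefficients, of the operators $\partial_w^j\partial_{y'}^\iota$ with $j\le n(Z)$ and $j+|\iota|\le|Z|$. So for the first bound in \eqref{n2} it suffices to show that $|r^j\partial_w^jg|\le C\sum_{i\le j}\sup|\partial_r^i\hat g|$ for $j\ge1$. The Taylor polynomial of $\hat g$ in $r$ of degree $j-1$ is even, so $\partial_w^j$ annihilates it. The remainder $R$ satisfies $|\partial_r^iR|\le C|r|^{j-i}\sup|\partial_r^j\hat g|$ for $i\le j$. Since $r^j\partial_w^j=\sum_{i=1}^jc_{ij}r^{i-j}\partial_r^i$, the claim follows. The second bound in \eqref{n2} follows from the first, because $w^s$ is integrable.

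For \eqref{n3}, write $\partial_r^n=\sum_{n/2\le j\le n}c'_{nj}r^{2j-n}\partial_w^j$. The $L^2(\widehat\Omega)$ norm of $r^{2j-n}\partial_w^j\partial_{y'}^\iota f$ is an $L^2(\Omega)$ norm with weight $w^{2j-n-1/2}$. Apply \eqref{hardy} $l$ times, with $l=\lceil\alpha\rceil+1+n-j$. This produces the derivatives $\partial_w^{j+i}\partial_{y'}^\iota f$, $i\le l$, with a weight of exponent
\[
2j-n-\tfrac12+2l\ge\alpha+j+l .
\]
Their order is at most $|\iota|+n+\lceil\alpha\rceil+1$. By \eqref{Omap}, $\|\hat f\|_{H^k(\widehat\Omega)}\le C\|f\|_{k+\lceil\alpha\rceil+1,\alpha}$. The embedding $H^{k+2}\subset C^k$ on $\widehat\Omega$ finishes the proof.
\end{proof}

Let $\cY$ and $\cX$ be the Fr\'echet spaces of continuous, respectively $C^2$, maps from $[0,\infty)$ to $C^\infty(\Ob;\R^3)$ for which all the norms
\[
\|f\|_{\cY_k}=\sup_{\tau\ge0}e^{\delta\tau}|f(\tau)|_k,\qquad \|\eta\|_{\cX_k}=|\eta(0)|_k+\|\eta'\|_{\cY_k}+\|\eta''\|_{\cY_k}
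\]
are finite. Every $\eta\in\cX$ has a limit $\eta(\infty)$ in $C^\infty(\Ob)$, and $\sup_\tau|\eta|_k\le C\|\eta\|_{\cX_k}$. By \eqref{rate}, every freely expanding solution gives an element $\eta$ of $\cX$.

\subsection{A priori estimates}

Let $\cL$ be any operator of the form \eqref{L} on an interval $[0,\tau_*]$. Its coefficients are continuous in $\tau$ with values in $C^\infty(\Ob)$, and $G,\phi,\Phi,q$ are $C^1$ in $\tau$. Assume that $G,\Phi\ge c_0I$ and $\phi\ge c_0$ for some $c_0>0$. For a solution of $\cL z=f$, set
\begin{align*}
A_k&=1+\sup_{[0,\tau_*]}\big|(G,\phi,\Phi,q,q',b,\omega,\Gamma,C_0,\dots,C_3)\big|_{k+3}+\sup_{[0,\tau_*]}e^{\delta\tau}|(G',\phi',\Phi')|_0,\\
I_k&=|(z,z')(0)|_{k+2}+\sup_{[0,\tau_*]}e^{\delta\tau}|f|_{k+2}.
\end{align*}
In Sections 2.4--2.6, $C$ may depend on $k$, $\gamma$, $w$, $c_0$ and an upper bound for $A_0$. It does not depend on $\tau_*$, $\kappa_1$ or $\kappa_2$. Interpolation in $C^k(\widehat\Omega)$ gives
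\begin{equation}\label{interp}
A_iA_j\le CA_{i+j},\qquad A_iI_j\le C(I_{i+j}+A_{i+j}I_0).
\end{equation}

\begin{pro}\label{prop1}
If $z\in C^2([0,\tau_*];C^\infty(\Ob))$ and $\cL z=f$, then for every $k\ge0$,
\[
\sup_{[0,\tau_*]}\big(\|z\|_{k,\alpha}+e^{\delta\tau}\|z'\|_{k,\alpha}\big)\le C(I_k+A_kI_0).
\]
\end{pro}

We need two lemmas. The first shows that the operators in \eqref{L} commute with words up to terms controlled by the energy, provided that each letter $\partial_i$ raises the index of $S_s$ by one.

\begin{lemma}\label{lemcomm}
Let $|Z|=k$, $n(Z)=n$ and $s>-1$. For smooth $a$ and $f$,
\begin{gather}
\|Z(af)\|_{0,s+n}+\|[Z,a\partial_i]f\|_{0,s+n+1}+\|[Z,aw\partial_i]f\|_{0,s+n}\le C\sum_{j\le k}|a|_{k-j+1}\|f\|_{j,s},\label{c1}\\
\|Z(wf)\|_{0,\alpha+n-1}+\|(ZS_\alpha-S_{\alpha+n}Z)f\|_{0,\alpha+n-1}\le C\|f\|_{k,\alpha}.\label{c2}
\end{gather}
\end{lemma}

\begin{proof}
Since $[T_j,\partial_i]\in\cO(1,1)$ and $T_jw=0$, we have
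\begin{equation}\label{c3}
[Z,\partial_i]\in\cO(k,n+1),\quad [Z,w]\in\cO(k-1,n-1),\quad [Z,w\partial_i]\in\cO(k,n)+w\,\cO(k,n+1).
\end{equation}
Leibniz' rule gives $Z(ag)=\sum(Z_1a)(Z_2g)$, where $Z_1$ and $Z_2$ run over complementary subwords. Thus $n(Z_1)+n(Z_2)=n$. We attach the factor $w^{n(Z_1)/2}$ to $Z_1a$ and use \eqref{n2}. With $g=f$ this bounds the first term in \eqref{c1}. Now take $g=\partial_if$ or $g=w\partial_if$. The terms with $|Z_1|\ge1$ contain $j=|Z_2|+1\le k$ derivatives of $f$, and $|Z_1|=k-j+1$. They are bounded by \eqref{Omap} and \eqref{c3}. The remaining terms of the commutators are $a[Z,\partial_i]f$ and $a[Z,w\partial_i]f$, to which \eqref{c3} applies. This proves \eqref{c1}.

For \eqref{c2}, let
\[
\cR(k,n)=\cO(k,n-1)+\cO(k-1,n)+w\,\cO(k,n+1).
\]
Every $R\in\cR(k,n)$ satisfies $\|Rf\|_{0,\alpha+n-1}\le C\|f\|_{k,\alpha}$. For the first and third summands this is \eqref{Omap}. For the second it follows from \eqref{hardy} and \eqref{Omap}, since $\alpha+n-1>-1$. By \eqref{c3}, the operator $f\mapsto Z(wf)$ belongs to $\cR(k,n)$.

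We show by induction on $k$ that $ZS_\alpha-S_{\alpha+n}Z\in\cR(k,n)$. We have $T_j\cR(k,n)\subset\cR(k+1,n)$ and $\partial_j\cR(k,n)\subset\cR(k+1,n+1)$. Moreover,
\begin{align*}
(T_jS_s-S_sT_j)f&=w[T_j,\partial_i]f^i+s\,(T_j\nabla w)\cdot f,\\
(\partial_jS_s-S_{s+1}\partial_j)f&=(\partial_jw\,\partial_i-\partial_iw\,\partial_j)f^i+s\,f\cdot\nabla\partial_jw .
\end{align*}
The first operator is in $w\,\cO(1,1)+\cO(0,0)$. The second is in $\cO(1,0)$, because $\partial_jw\,\partial_i-\partial_iw\,\partial_j$ is either $0$ or one of the fields $\pm T_l$. Composed with $Z$ on the right, they lie in $\cR(k+1,n)$ and $\cR(k+1,n+1)$ respectively. This completes the induction.
\end{proof}

The second lemma treats the principal terms and the term produced by the current. Define
\[
\mathfrak B_{s,q}(f,g)=\int_\Omega w^s f\cdot(Yg\times q)\,dy .
\]

\begin{lemma}\label{lemibp}
Let $s>0$. For smooth vector fields $f,g$ and a smooth function $\psi$,
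\begin{gather}
\int_\Omega w^sf\cdot\nabla\psi\,dy=-\int_\Omega w^{s-1}\psi\,S_sf\,dy,\label{i1}\\
\Big|\int_\Omega w^s\big[f\cdot(w\,b\times\curl g)-g\cdot Kf\big]dy\Big|\le C\|f\|_{0,s}\|g\|_{0,s},\label{i2}\\
|\mathfrak B_{s,q}(f,g)-\mathfrak B_{s,q}(g,f)|\le C\|f\|_{0,s}\|g\|_{0,s},\label{i3}\\
|\mathfrak B_{s,q}(f,f)|\le C\|f\|_{0,s}\big(\|Kf\|_{0,s}+\|f\|_{0,s}\big).\label{lowbeta}
\end{gather}
Here $C$ depends only on $s$, $w$, $\|(b,q)\|_{C^1(\Ob)}$ and $\sup|\Gamma|$.
\end{lemma}

\begin{proof}
No boundary terms occur, since $s>0$. Identity \eqref{i1} follows from $\dv(w^sf)=w^{s-1}S_sf$. For \eqref{i2}, write $b\times\curl g=b^j\nabla g^j-b\cdot\nabla g$ and integrate by parts. Derivatives that fall on $w^{s+1}b$ are $O(w^s)$. For the same reason,
\begin{equation}\label{Yint}
\Big|\int_\Omega w^s\,Y\psi\,dy\Big|\le C\int_\Omega w^s|\psi|\,dy.
\end{equation}
The integrand in \eqref{i3} is $w^sq\cdot Y(f\times g)$, so \eqref{i3} follows from \eqref{Yint}.

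To prove \eqref{lowbeta}, put $g=Kf+\Gamma f$, so that $Yf=g+w\,b\dv f$. For $\vartheta>0$ let
\[
e=\frac{b}{\sqrt{|b|^2+\vartheta^2}},\qquad e_*=e\times q.
\]
We have $|\nabla e|\le C(|b|^2+\vartheta^2)^{-1/2}$, and $Y$ contains a factor $b$. Hence
\[
|e|+|e_*|+|Ye|+|Ye_*|\le C\qquad\text{uniformly in }\vartheta .
\]
Decomposing $Yf$ along $e$, we get
\[
f\cdot(Yf\times q)=(q\times f)\cdot(I-e\otimes e)Yf+(e_*\cdot f)(e\cdot Yf).
\]
Since $|(I-e\otimes e)b|\le\vartheta$, the first term is at most $C|f|(|g|+\vartheta|\nabla f|)$ in absolute value. Since $e_*\cdot b=0$, we have $e_*\cdot Yf=e_*\cdot g$. The second term is therefore equal to
\[
Y\big[(e_*\cdot f)(e\cdot f)\big]-(e_*\cdot g)(e\cdot f)-(Ye_*\cdot f)(e\cdot f)-(e_*\cdot f)(Ye\cdot f).
\]
Multiply by $w^s$, integrate, use \eqref{Yint}, and let $\vartheta\to0$. This gives \eqref{lowbeta}.
\end{proof}

\subsection{Proof of Proposition \ref{prop1}}

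Set $v=z'$, $\sigma=\mu_1Sz$, $\beta=\mu_2Kz$ and
\[
\cN_k=\|z\|_{k,\alpha}+\|v\|_{k,\alpha}+\|\sigma\|_{k,\alpha-1}+\|\beta\|_{k,\alpha}.
\]
We prove by induction on $k$ both the proposition and the bound $\cN_k\le C(I_k+A_kI_0)$. Let $H$ be any constant larger than $I_k+A_kI_0$. By the induction hypothesis, which is empty for $k=0$, together with \eqref{interp} and Lemma \ref{lemnorm},
\begin{equation}\label{ind}
\sum_{j<k}A_{k-j}\cN_j+\cN_k(0)+e^{\delta\tau}\|G^{-1}f\|_{k,\alpha}\le CH .
\end{equation}

\subsubsection*{Step 1: The differentiated system}
Because $S$ and $K$ do not depend on time,
\begin{equation}\label{sb}
\sigma'+\frac\lambda2\sigma=\mu_1Sv,\qquad \beta'+\frac12\beta=\mu_2Kv.
\end{equation}
Let $|Z|\le k$ and $s=\alpha+n(Z)$. Multiply $\cL z=f$ by $G^{-1}$, apply $Z$, and multiply by $G$ again. Apply $Z$ to \eqref{sb} as well. We obtain
\begin{equation}\label{sys}
\begin{cases}
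G(Zv'+Zv)-\mu_1\nabla(\phi Z\sigma)+\mu_2\,w\,b\times\curl(\Phi Z\beta)+\mu_2^2\,YZz\times q=R_1,\\[1mm]
Z\sigma'+\frac\lambda2Z\sigma-\mu_1S_sZv=R_2,\\[1mm]
Z\beta'+\frac12Z\beta-\mu_2KZv=R_3 .
\end{cases}
\end{equation}
We estimate the remainders by Lemma \ref{lemcomm}.
\begin{itemize}
\item The operator $G^{-1}\nabla(\phi\,\cdot)$ acting on $\sigma$ has the form $a^i\partial_i+a$. We use \eqref{c1} with weight index $\alpha-1$.
\item The operators acting on $\beta$ and $z$ in the first equation, and the operator $K$, have the form $a^iw\partial_i+a$. We use \eqref{c1} with weight index $\alpha$.
\item The terms containing $C_0,\dots,C_3$ are products, covered by \eqref{c1}. Here $\|\sigma\|_{j,\alpha}\le C\|\sigma\|_{j,\alpha-1}$.
\item We have $R_2=\mu_1(ZS_\alpha-S_sZ)v+\mu_1Z(w\,\omega\cdot v)$, to which \eqref{c2} and \eqref{c1} apply.
\end{itemize}
By the product and composition inequalities on $\widehat\Omega$, all these coefficients satisfy $|a|_{i+1}\le CA_i$. Apart from $GZ(G^{-1}f)$, each term of the remainders carries a factor $e^{-\delta\tau}$, $\mu_1$ or $\mu_2$, and $|\mu_1|,|\mu_2|\le2e^{-\delta\tau}$. Using \eqref{ind}, we conclude that
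\begin{equation}\label{rem}
\|R_1\|_{0,s}+\|R_2\|_{0,s-1}+\|R_3\|_{0,s}\le Ce^{-\delta\tau}(\cN_k+H).
\end{equation}
Put $W=(\|z\|_{k,\alpha}^2+H^2)^{1/2}$. The estimate of $[Z,K]z$ by \eqref{c1} and \eqref{ind} also gives
\begin{equation}\label{KZ}
\|\mu_2KZz-Z\beta\|_{0,s}\le Ce^{-\tau/2}W .
\end{equation}

\subsubsection*{Step 2: The basic energy}
In the sums below, $Z$ runs over $|Z|\le k$ and $s=\alpha+n(Z)$. Define
\[
E^2=\sum_Z\int_\Omega\Big[w^s\big(GZv\cdot Zv+\Phi Z\beta\cdot Z\beta\big)+w^{s-1}\phi|Z\sigma|^2\Big]dy .
\]
Then $E+W$ is comparable to $\cN_k+H$. Multiply the three equations in \eqref{sys} by $2w^sZv$, $2w^{s-1}\phi Z\sigma$ and $2w^s\Phi Z\beta$, integrate, and add. The terms containing $\mu_1$ cancel by \eqref{i1}. By \eqref{i2}, the two terms containing $\mu_2$ to the first power cancel up to $C|\mu_2|E^2$. The derivatives $G',\phi',\Phi'$ contribute at most $Ce^{-\delta\tau}E^2$. The damping coefficients are $2$, $\lambda$ and $1$, and each is at least $\nu$. With \eqref{rem}, we arrive at
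\begin{equation}\label{E1}
(E^2)'+\nu E^2+2\mu_2^2\sum_Z\mathfrak B_{s,q}(Zv,Zz)\le Ce^{-\delta\tau}(E+W)E .
\end{equation}

\subsubsection*{Step 3: The contribution of the current}
Let
\[
Q=\mu_2^2\sum_Z\mathfrak B_{s,q}(Zz,Zz),\qquad \widetilde Q=\mu_2^2\sum_Z\mathfrak B_{s,q'}(Zz,Zz).
\]
By \eqref{lowbeta}, applied to $q$ and to $q'$, and by \eqref{KZ},
\begin{equation}\label{Q1}
|Q|+|\widetilde Q|\le Ce^{-\tau/2}W\big(E+e^{-\tau/2}W\big).
\end{equation}
The field $Y$ does not depend on time, and $(\mu_2^2)'=-\mu_2^2$. So \eqref{i3} gives
\begin{equation}\label{Q2}
\Big|Q'+Q-\widetilde Q-2\mu_2^2\sum_Z\mathfrak B_{s,q}(Zv,Zz)\Big|\le Ce^{-\tau}WE .
\end{equation}
By \eqref{Q1} there is a constant $C_*$ with $|Q|\le\frac12E^2+C_*e^{-\tau}W^2$. Define
\[
\cE^2=E^2+Q+(C_*+1)e^{-\tau}W^2 .
\]
Then $\cE$ is comparable to $E+e^{-\tau/2}W$. Also $|W'|\le CE$, and therefore
\begin{equation}\label{Q3}
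(e^{-\tau}W^2)'+\nu e^{-\tau}W^2\le Ce^{-\tau}WE .
\end{equation}
By \eqref{Q1}, $|Q|+|\widetilde Q|\le Ce^{-\delta\tau}W\cE$. Combining this with \eqref{E1}, \eqref{Q2} and \eqref{Q3}, and dividing by $2\cE>0$, we obtain
\begin{equation}\label{ode}
\cE'+\frac\nu2\cE\le Ce^{-\delta\tau}(\cE+W),\qquad W'\le C\cE .
\end{equation}

\subsubsection*{Step 4: Integration in time}
For a small constant $c>0$, \eqref{ode} implies $(\cE+cW)'\le Ce^{-\delta\tau}(\cE+cW)$. The factor $e^{-\delta\tau}$ is integrable, and $\cE(0)+W(0)\le CH$ by \eqref{ind}. Hence $\cE+W\le CH$ on $[0,\tau_*]$. We insert this in the first inequality of \eqref{ode}. Since $\delta<\nu/2$, it follows that $\cE\le Ce^{-\delta\tau}H$. Letting $H$ decrease to $I_k+A_kI_0$ completes the induction. \qed

\subsection{Existence for the linearized problem}\label{seclin}

\begin{pro}\label{prop2}
Let $\cL$ be as in Proposition \ref{prop1}, but on $[0,\infty)$, with all $A_k$ finite. For $z_0,z_1\in C^\infty(\Ob)$ and $f\in\cY$, the problem $\cL z=f$, $(z,z')(0)=(z_0,z_1)$ has a unique solution $z\in\cX$. With $k_1=k_0+4$,
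\begin{equation}\label{tame}
\|z\|_{\cX_k}\le C(I_{k+k_1}+A_{k+k_1}I_0).
\end{equation}
\end{pro}

\begin{proof}
For a solution on any finite interval, Proposition \ref{prop1} and \eqref{n3} bound $|z|_k+e^{\delta\tau}|z'|_k$. The equation, \eqref{n1} and \eqref{interp} then bound $e^{\delta\tau}|z''|_k$. This gives uniqueness and \eqref{tame}, uniformly in the length of the interval. It remains to solve the problem on each interval $[0,\tau_*]$. Since there are no boundary conditions, we can use the classical method of analytic approximation \cite{Sch}.

\emph{Step 1: Polynomial coefficients.} Suppose that $G,\phi,\Phi,q,C_0,\dots,C_3$ are polynomials in $(\tau,y)$, and that $b,\omega,\Gamma$ are polynomials in $y$. Recall that $w$ is a polynomial. Solved for $z''$, the equation is a linear system of Kovalevskaya type with coefficients analytic near $[0,\tau_*]\times\Ob$. For a linear system with polynomial data and source, the neighborhood in which the Cauchy--Kovalevskaya theorem gives a solution depends only on the coefficients; see \cite[Chapter 3]{John}. Local analytic solutions agree on overlaps. By compactness there is $\tau_1>0$ such that, for all $\tau_0\in[0,\tau_*)$, all polynomial data at $\tau_0$ and all polynomial $f$, an analytic solution exists near $([\tau_0,\tau_0+\tau_1]\cap[0,\tau_*])\times\Ob$.

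A forward translation in time preserves the form \eqref{L}, so Proposition \ref{prop1} applies on this interval. Polynomials are dense in $C^\infty(\Ob)$ and in $C([0,\tau_*];C^\infty(\Ob))$. Passing to the limit, we obtain a solution on the same interval for all smooth data and sources. Finitely many such steps reach $\tau_*$.

\emph{Step 2: General coefficients.} Approximate the coefficients by polynomials, in all the norms that enter the $A_k$ on $[0,\tau_*]$. We can keep $G,\Phi$ symmetric, $G,\phi,\Phi$ bounded below by $c_0/2$, and $b,\omega,\Gamma$ independent of time. Let $\cL_j$ be the resulting operators and $z_j$ the solutions given by Step 1. By the first paragraph of the proof, the $z_j$ are bounded in $C^2([0,\tau_*];C^\infty(\Ob))$. Therefore
\[
\cL_j(z_j-z_l)=(\cL_l-\cL_j)z_l\to0\quad\text{in }C([0,\tau_*];C^\infty(\Ob))\quad\text{as }j,l\to\infty.
\]
The same estimate shows that $(z_j)$ is a Cauchy sequence. Its limit is the required solution.
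\end{proof}

\subsection{Proof of Theorem \ref{thmL}}

We use the terminology of Hamilton \cite{Ham}. A continuous map $\mathcal P$ between graded Fr\'echet spaces is \emph{tame} if, near each point, $\|\mathcal P(x)\|_k\le C_k(1+\|x\|_{k+l})$ for all large $k$, with $l$ independent of $k$. It is \emph{smooth tame} if it is smooth and all its derivatives are tame. A graded space is \emph{tame} if its identity factors, by tame linear maps, through the space of sequences $(f_j)$ in some Banach space for which all the norms $\sum_je^{jk}\|f_j\|$ are finite. The following statement combines \cite[Part II, Theorem 3.1.1 and Part III, Theorem 1.1.1]{Ham}.

\medskip
\noindent\textbf{Nash--Moser theorem.} \emph{Let $\mathcal P$ be a smooth tame map from an open subset $\mathcal U$ of a tame space to a tame space. Suppose that $d\mathcal P(x)$ is invertible for all $x\in\mathcal U$, and that $(x,g)\mapsto d\mathcal P(x)^{-1}g$ is continuous and tame. Then $\mathcal P$ is locally invertible, and its local inverses are smooth tame.}

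\subsubsection*{Step 1: Verification of the hypotheses}
Give $\widehat\Omega$ the metric induced by $\R^4$. Let $\Pi_j$ be the spectral projection of $(1-\Delta)^{1/2}$ for the interval $[e^j,e^{j+1})$, $j\ge0$. These projections preserve evenness in $r$ and commute with $\partial_\tau$. Define a Banach space in the same way as $\cX_0$, with the even functions in $L^2(\widehat\Omega)$ in place of the continuous ones. By the Sobolev inequality, the maps $\eta\mapsto(\Pi_j\eta)$ and $(f_j)\mapsto\sum_j\Pi_jf_j$ are tame, and their composition is the identity. So $\cX$ is tame. The same argument applies to $\cY$ and to $C^\infty(\Ob)$ graded by $|\cdot|_k$.

Let $\mathcal U$ be the open set of pairs $(\ba,\eta)$ with $|\kappa|<2$, $m>0$, $\pi>0$, $\eta\in\cX$ and $\inf_{\tau,y}J>0$. Define
\[
\mathcal P(\ba,\eta)=\big(\ba,\ \eta(0),\ \eta'(0),\ \Psi(\ba,\eta)\big),
\]
with last component in $\cY$. By \eqref{PM}, the operators $P$ and $M$ are built from the derivatives $\partial_i$, products, and compositions with smooth functions. The derivatives are tame by \eqref{n1}. Products and compositions are smooth tame in the norms $C^k(\widehat\Omega)$, uniformly in $\tau$. Since $\delta<\nu$, the map $\mathcal P$ is smooth tame.

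The derivative $d\mathcal P$ is triangular. To invert it, we must solve $\Psi_\eta\zeta=g$ with $\zeta(0)$ and $\zeta'(0)$ prescribed. By Lemma \ref{lemlin}, this is the equation $\cL z=mF^\top g$ for $z=F^{-1}\zeta$. Because $\eta\in\cX$ and $\delta<\nu/2$, the same lemma shows the following. Near each point of $\mathcal U$, the constant $c_0$ is bounded below, $A_0$ is bounded, and $A_k\le C(1+|\ba|_{k+l}+\|\eta\|_{\cX_{k+l}})$ for a fixed $l$. By Proposition \ref{prop2}, $d\mathcal P$ is invertible and its inverse satisfies a tame estimate. Continuity of the inverse follows from this estimate and the identity
\[
d\mathcal P(x_1)^{-1}-d\mathcal P(x_2)^{-1}=d\mathcal P(x_1)^{-1}\big(d\mathcal P(x_2)-d\mathcal P(x_1)\big)d\mathcal P(x_2)^{-1}.
\]

\subsubsection*{Step 2: Existence and stability}
Let $\bar\eta=\bar\xi/(1+t)$. By \eqref{rate}, $(\bar\ba,\bar\eta)\in\mathcal U$, and $\Psi(\bar\ba,\bar\eta)=0$. The Nash--Moser theorem gives a smooth tame map $\bd\mapsto\eta\in\cX$, defined near $\bar\bd$, such that $\eta$ solves \eqref{Psi} and $\bar\bd\mapsto\bar\eta$. Every neighborhood of $\bar\bd$ in $C^\infty$ contains a ball $\|\bd-\bar\bd\|_{C^N}\le\varepsilon_1$. The equation shows that $\eta$ is also $C^\infty$ in time.

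The maps $\bar\eta(\tau)$, $0\le\tau\le\infty$, form a compact family of embeddings, and embeddings are open in $C^1(\Ob)$. After decreasing $\varepsilon_1$, all the maps $\eta(\tau)$, $0\le\tau\le\infty$, are therefore embeddings. So $\xi=(1+t)\eta$ is a freely expanding solution of \eqref{lag}.

The derivative of $\bd\mapsto\eta$ is tame, and it is linear in the increment. We integrate it along the segment from $\bar\bd$ to $\bd$. For some fixed $l$, and after increasing $N$ and decreasing $\varepsilon_1$ if necessary, this gives
\[
\|\eta-\bar\eta\|_{\cX_k}\le C_k\Big(|\bd-\bar\bd|_{k+l}+\big(1+|\bar\bd|_{k+l}+|\bd-\bar\bd|_{k+l}\big)|\bd-\bar\bd|_l\Big)\le C_k|\bd-\bar\bd|_{k+l}.
\]
Now \eqref{lip} follows from \eqref{n1} and $\partial_t\xi=\eta+\eta'$.

\subsubsection*{Step 3: Uniqueness}
Let $\eta_1,\eta_2$ be smooth solutions of \eqref{Psi} with the same data, and let $\zeta=\eta_2-\eta_1$. On a short interval $[0,\tau_*]$, Taylor's formula gives $\Psi_\eta(\ba,\eta_1)\zeta=R$, where $R$ is a quadratic form in $(\nabla\zeta,\nabla^2\zeta)$ with smooth coefficients. Thus $|R|_k\le C|\zeta|_{k+4}|\zeta|_4$. By Lemma \ref{lemlin}, Proposition \ref{prop1} and \eqref{n3},
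\[
\sup_{[0,\tau_*]}|\zeta|_4\le C\sup_{[0,\tau_*]}|\zeta|_{k_0+10}\,\sup_{[0,\tau_*]}|\zeta|_4,
\]
with $C$ independent of small $\tau_*$. The first supremum on the right tends to zero as $\tau_*\to0$. Hence $\zeta=0$ for a short time. Equation \eqref{lag} is autonomous, so the argument can be restarted at any time up to which the solutions agree. They therefore agree as long as both exist. \qed

\section{Global solutions in Eulerian coordinates}\label{sec3}

\subsection{Proofs of Theorems \ref{thm1} and \ref{thm2}}

Let $\xi$ be a smooth solution of \eqref{lag} with $\kappa=1$, whose data come from admissible data through \eqref{data}. Put $\Omega(t)=\xi(t,\Omega)$ and $u=\partial_t\xi\circ\xi^{-1}$, and define $\rho,p,B$ by \eqref{frozen}. The evolution equations in \eqref{mhd} and the conditions \eqref{bc} hold by construction. By the Piola identity, $\mathcal J\,(\dv B)\circ\xi=\dv(w^{1+\alpha/2}b)$ does not depend on time, so $\dv B=0$. Conversely, every smooth solution of \eqref{mhd}--\eqref{bc} gives a solution of \eqref{lag}. Uniqueness in both theorems thus follows from Step 3 above.

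\begin{proof}[Proof of Theorem \ref{thm1}]
Let $V_0=U\circ\xi_0$. For $\kappa=0$, the solution of \eqref{lag} is $\bar\xi=\xi_0+tV_0$, and
\[
\frac{\bar\xi}{1+t}=\big((1-\theta)\,\mathrm{id}+\theta U\big)\circ\xi_0,\qquad \theta=\frac t{1+t}.
\]
By the hypothesis on $U$, this solution is freely expanding. Theorem \ref{thmL} with $\bar\kappa=0$ gives a freely expanding solution $\xi_\kappa$ for all small $\kappa>0$, the other data being unchanged. For $\Lambda=1/\kappa$, the map $\xi(t)=\xi_\kappa(\Lambda t)$ solves \eqref{lag} with coupling constant $1$ and initial velocity $\Lambda V_0$. It is freely expanding as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\bar\xi_0$ be the embedding chosen for the reference solution. Replacing $w_0$ by $w\circ\bar\xi_0^{-1}$ changes each $\Delta_k$ only by a bounded factor. For the perturbed data take $\xi_0=\Theta\circ\bar\xi_0$. By \eqref{data} and the product and composition inequalities, $\|\bd-\bar\bd\|_{C^k}\le C_k\Delta_{k+1}$ when $\Delta_1$ is small. Now apply Theorem \ref{thmL} with $\kappa=\bar\kappa=1$, and increase $N$ by one.
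\end{proof}

\subsection{Proof of Theorem \ref{thm3}}

Write $\xi=(1+t)\eta$ and $\eta_\infty=\eta(\infty)$. In Lagrangian coordinates, \eqref{frozen} gives
\begin{gather*}
u-\frac x{1+t}=\eta',\qquad \rho=\frac{w^\alpha m}{(1+t)^3J},\qquad \frac p\rho=\frac{w\pi^{\alpha+1}J^{1-\gamma}}{(1+t)^{\lambda}m},\qquad \frac B{\sqrt\rho}=\frac{wFb}{\sqrt{(1+t)mJ}},\\
(1+t)\int_{\Omega(t)}|B|^2dx=\int_\Omega w^{\alpha+2}\frac{|Fb|^2}{J}\,dy .
\end{gather*}
Moreover $\nabla_x=(1+t)^{-1}\nabla_\eta$, and the coefficients of $\nabla_\eta$ are bounded in every $C^k(\Ob)$, uniformly in time. With \eqref{rate}, this proves the pointwise bounds and the assertions about $\mathfrak m$.

Let $\gamma>4/3$, so that $\lambda>1$. By \eqref{rate}, $\eta-\eta_\infty=O((1+\tau)e^{-\tau})$ in every $C^k(\Ob)$. Hence, for some $c>0$,
\[
\partial_t^2\xi=-(1+t)^{-1-\lambda}P(\eta)-(1+t)^{-2}M(\eta)=-(1+t)^{-2}M(\eta_\infty)+O\big((1+t)^{-2-c}\big).
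\]
Since $\partial_t\xi\to\eta_\infty$, two integrations give the expansion in \eqref{log}, with $X_1\circ\xi_0=M(\eta_\infty)$.

Let $B_\infty$ be the field on $\eta_\infty(\Omega)$ defined by \eqref{frozen} with $\eta_\infty$ in place of $\xi$. It is $C^1$ up to the boundary, is divergence free, and vanishes on the boundary. Integration by parts gives
\[
\int_\Omega w^\alpha m\,\eta_\infty\cdot M(\eta_\infty)\,dy=\int x\cdot\Big(\frac12\nabla|B_\infty|^2-B_\infty\cdot\nabla B_\infty\Big)dx=-\frac12\int|B_\infty|^2dx=-\frac{\mathfrak m}2 .
\]
This is the identity in \eqref{log}. \qed

\subsection{Stability of explicit solutions}

\begin{corollary}\label{cor}
The following solutions are freely expanding. They are therefore stable in the sense of Theorem \ref{thm2}, under perturbations of the domain, velocity, density, pressure and magnetic field.
\begin{enumerate}
\item[(i)] For $\gamma=4/3$, the self-similar clouds $X=a(t)x$ with admissible data such that
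\begin{equation}\label{low}
u_0=a_1x,\qquad \nabla p_0-\curl B_0\times B_0=-\chi\rho_0x,
\end{equation}
where $a_1\in\R$ and $\chi>0$ are arbitrary.
\item[(ii)] For $\gamma>1$, the affine motions $\xi=A(t)y$ of \cite{Sid17} with $B=0$, whenever $\det A(t)\ge c(1+t)^3$ for some $c>0$.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) Here $\lambda=1$, so $P$ and $M$ have the same homogeneity. By \eqref{low}, equation \eqref{lag} reduces to $\ddot a=\chi a^{-2}$ with $a(0)=1$ and $\dot a(0)=a_1$. The quantity $\frac12\dot a^2+\chi/a$ is conserved. So $a$ is global, positive and convex, and $\dot a\to(a_1^2+2\chi)^{1/2}>0$.

(ii) In this case $\Omega$ is the unit ball, $w=1-|y|^2$, $m=2(\alpha+1)$, $\pi=1$ and $b=0$. Equation \eqref{lag} becomes $\ddot A=(\det A)^{1-\gamma}A^{-\top}$. The quantity $\frac12|\dot A|^2+\alpha(\det A)^{1-\gamma}$ is conserved, so $|A|\le C(1+t)$. The lower bound on $\det A$ then gives $|A^{-1}|\le C(1+t)^{-1}$ and $|\ddot A|\le C(1+t)^{-1-\lambda}$. Thus $A(t)/(1+t)$ converges, and its limit has determinant at least $c$.
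\end{proof}

Condition \eqref{low} is Low's ansatz \cite{Low} without gravity. It has admissible solutions whose field reaches the boundary. On the unit ball let $w_0=1-|x|^2$ and $\varpi^2=x_1^2+x_2^2$, and for $0<\ell<4$ set
\[
\rho_0=w_0^3(8-5\ell w_0\varpi^2),\qquad p_0=w_0^4(1-\ell w_0\varpi^2),\qquad B_0=\sqrt\ell\,w_0^{5/2}(-x_2,x_1,0).
\]
These data are admissible for $\gamma=4/3$, because $\alpha=3$ and $w_0\varpi^2\le\frac14$. A direct computation gives
\[
-\curl B_0\times B_0=\nabla(\ell w_0^5\varpi^2)+5\ell w_0^4\varpi^2x,
\]
so \eqref{low} holds with $\chi=1$. The maximum of $|B_0|^2/p_0$ tends to infinity as $\ell\to4$. Each of these clouds is nonlinearly stable, including those that start at rest or contract at first. Since \eqref{mhd} is reversible and $a_1$ is arbitrary, all nearby admissible data give solutions that are smooth for every $t\in\R$.

\begin{thebibliography}{99}
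\small

\bibitem{Ali} S. Alinhac, Existence d'ondes de rar\'efaction pour des syst\`emes quasi-lin\'eaires hyperboliques multidimensionnels, Comm. Partial Differential Equations 14 (1989), 173--230.

\bibitem{BSS} C. Bardos, C. Sulem and P.-L. Sulem, Longtime dynamics of a conductive fluid in the presence of a strong magnetic field, Trans. Amer. Math. Soc. 305 (1988), 175--191.

\bibitem{BFKK} I. B. Bernstein, E. A. Frieman, M. D. Kruskal and R. M. Kulsrud, An energy principle for hydromagnetic stability problems, Proc. Roy. Soc. London Ser. A 244 (1958), 17--40.

\bibitem{Cai} Y. Cai, Global nonlinear stability of the plasma-vacuum free boundary problem for the 2D ideal incompressible MHD, arXiv:2609.10009.

\bibitem{CS} D. Coutand and S. Shkoller, Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum, Arch. Ration. Mech. Anal. 206 (2012), 515--616.

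\bibitem{DHL} M. M. Disconzi, Z. Hu and C. Luo, On a class of global solutions to 3D free-boundary relativistic Euler equations with a physical vacuum boundary, arXiv:2601.15010.

\bibitem{GL} S. E. Gibson and B. C. Low, A time-dependent three-dimensional magnetohydrodynamic model of the coronal mass ejection, Astrophys. J. 493 (1998), 460--473.

\bibitem{Gra} M. Grassin, Global smooth solutions to Euler equations for a perfect gas, Indiana Univ. Math. J. 47 (1998), 1397--1432.

\bibitem{HJ} M. Had\v zi\'c and J. Jang, Expanding large global solutions of the equations of compressible fluid mechanics, Invent. Math. 214 (2018), 1205--1266.

\bibitem{Ham} R. S. Hamilton, The inverse function theorem of Nash and Moser, Bull. Amer. Math. Soc. (N.S.) 7 (1982), 65--222.

\bibitem{HTWW} X. Hu, Y. Tu, C. Wang and H. Wen, Global existence and stability of near-affine solutions of compressible elastodynamics, arXiv preprint, December 2025.

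\bibitem{JM} J. Jang and N. Masmoudi, Well-posedness of compressible Euler equations in a physical vacuum, Comm. Pure Appl. Math. 68 (2015), 61--111.

\bibitem{John} F. John, Partial Differential Equations, 4th ed., Springer, New York, 1982.

\bibitem{LQ} J. Li and L. Qiao, Global well-posedness of the inviscid resistive isentropic compressible MHD system, arXiv:2508.13627.

\bibitem{Lin} H. Lindblad, Well posedness for the motion of a compressible liquid with free surface boundary, Comm. Math. Phys. 260 (2005), 319--392.

\bibitem{LZ} H. Lindblad and J. Zhang, Anisotropic regularity of the free-boundary problem in compressible ideal magnetohydrodynamics, arXiv:2106.12173.

\bibitem{Low} B. C. Low, Self-similar magnetohydrodynamics. I. The $\gamma=4/3$ polytrope and the coronal transient, Astrophys. J. 254 (1982), 796--805.

\bibitem{Mak} T. Makino, On spherically symmetric motions of a gaseous star governed by the Euler--Poisson equations, Osaka J. Math. 52 (2015), 545--580.

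\bibitem{PHJ} S. Parmeshwar, M. Had\v zi\'c and J. Jang, Global expanding solutions of compressible Euler equations with small initial densities, Quart. Appl. Math. 79 (2021), 273--334.

\bibitem{QWXZ} L. Qiao, J. Wu, F. Xu and X. Zhai, Stabilization by a background magnetic field: global well-posedness of the compressible isentropic ideal MHD equations with velocity damping, arXiv:2605.04462.

\bibitem{Ram} M. A. Rammaha, On the formation of singularities in magnetohydrodynamic waves, J. Math. Anal. Appl. 188 (1994), 940--955.

\bibitem{RHJ} C. Rickard, M. Had\v zi\'c and J. Jang, Global existence of the nonisentropic compressible Euler equations with vacuum boundary surrounding a variable entropy state, Nonlinearity 34 (2021), 33--91.

\bibitem{Sch} J. Schauder, Das Anfangswertproblem einer quasilinearen hyperbolischen Differentialgleichung zweiter Ordnung in beliebiger Anzahl von unabh\"angigen Ver\"anderlichen, Fund. Math. 24 (1935), 213--246.

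\bibitem{Serre} D. Serre, Solutions classiques globales des \'equations d'Euler pour un fluide parfait compressible, Ann. Inst. Fourier 47 (1997), 139--153.

\bibitem{SS} S. Shkoller and T. C. Sideris, Global existence of near-affine solutions to the compressible Euler equations, Arch. Ration. Mech. Anal. 234 (2019), 115--180.

\bibitem{Sid85} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985), 475--485.

\bibitem{Sid17} T. C. Sideris, Global existence and asymptotic behavior of affine motion of 3D ideal fluids surrounded by vacuum, Arch. Ration. Mech. Anal. 225 (2017), 141--176.

\bibitem{TW} Y. Trakhinin and T. Wang, Well-posedness of free boundary problem in non-relativistic and relativistic ideal compressible magnetohydrodynamics, Arch. Ration. Mech. Anal. 239 (2021), 1131--1176.

\bibitem{Whi} H. Whitney, Differentiable even functions, Duke Math. J. 10 (1943), 159--160.

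\end{thebibliography}

\end{document}
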